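\documentclass[11pt]{amsart}
\usepackage{fullpage,hyperref,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{pgr}[theorem]{}
\newtheorem{qst}[theorem]{Question}
\newtheorem{ntn}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\ca}[1]{$\mathrm{C}^*$-algebra#1}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Bd}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Mult}{\mathcal{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
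\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\title{Cancelling a pure C*-algebra from a tensor product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L06; Secondary 46L05, 46L35}

\begin{document}

\begin{abstract}
Let $G$ be an ICC hyperbolic group, so that $A=C_r^*(G)$ is simple and pure. Let $B_1$ and $B_2$ be separable \ca{s} such that $B_1\otimes A$ and $B_2\otimes A$ are stably isomorphic. We prove that $B_1$ and $B_2$ are stably isomorphic provided that
\begin{enumerate}
\item $B_1$ is prime (e.g., simple); or
\item $G$ has property (T).
\end{enumerate}

We also prove unique prime factorization for tensor products of such group \ca{s}, and we show that $B\otimes A$ is $\Z$-stable only if $B$ is. The latter answers a question of Seth and Vilalta.
\end{abstract}
\maketitle

\section{Introduction}

A \ca{} is \emph{pure}, in the sense of Winter \cite{Win}, if its Cuntz semigroup is almost unperforated and almost divisible. Every \ca{} that absorbs the Jiang--Su algebra $\Z$ is pure \cite{Ror,Win}, and pureness is exactly what the Cuntz semigroup retains of $\Z$-absorption \cite[Theorem~7.3.11]{APT}. Unlike $\Z$-stability, it also holds for the basic non-nuclear examples. For instance, $C_r^*(G)$ is pure for every hyperbolic group $G$ with infinite conjugacy classes (ICC) \cite{AGKP}.

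One would therefore like to know how much of the structure and classification theory of $\Z$-stable algebras extends to pure ones. Several parts do. Finite simple pure \ca{s} have stable rank one \cite{Lin}, and unital simple pure \ca{s} whose quasitraces are traces are $K$-stable \cite{EHSSTW}. Isomorphism and classification theorems for non-nuclear pure \ca{s} have also begun to appear \cite{ELN,HP,Naw,Shl}.

A central use of $\Z$ is as a tensor factor. Passing from $B$ to $B\otimes\Z$ repairs the Cuntz semigroup. If $B$ is unital, simple, separable, nuclear and satisfies the UCT, it also erases everything except $K$-theory and traces \cite{CGSTW}. Seth and Vilalta showed that any simple pure \ca{} $A$ performs the same repair on unital separable ASH-algebras $B$, in that $B\otimes A$ is pure \cite[Theorem~6.7]{SV}. They asked whether $B\otimes C_r^*(\F_2)$ is even $\Z$-stable when $B$ is a Villadsen algebra without strict comparison \cite[Question~6.9]{SV}. The general problem behind this question is to determine what information about $B$ is lost in $B\otimes A$. Our main result shows that there are simple pure \ca{s} $A$ for which, up to stable isomorphism, nothing is lost.

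\begin{mainthm}[\ref{thm:Exchange}]\label{main:A}
Let $G$ be an ICC hyperbolic group, and let $B_1$ and $B_2$ be separable \ca{s}. Suppose that
\begin{enumerate}
\item $B_1$ is prime; or
\item $G$ has property \textup{(T)}.
\end{enumerate}

Then $B_1\otimes C_r^*(G)$ and $B_2\otimes C_r^*(G)$ are stably isomorphic if and only if $B_1$ and $B_2$ are.
\end{mainthm}

The algebras $B_i$ need not be nuclear, exact or unital, and they need not have traces. Thus $C_r^*(\F_2)$ cancels from tensor products with all simple separable \ca{s}. If $G$ is a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$, then $C_r^*(G)$ cancels from tensor products with \emph{all} separable \ca{s}. To our knowledge, no unital simple infinite-dimensional \ca{} was known to have either property. Clearly no $\Z$-stable algebra does.

Stable isomorphism cannot be replaced by isomorphism in Theorem~\ref{main:A} (Remark~\ref{rem:Stable}). Nor can the roles of the two factors be reversed, since Nawata has shown that $\mathcal O_2\otimes C_r^*(\F_2)\cong\mathcal O_2\otimes C_r^*(\F_3)$ \cite{Naw}.

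The simplest instance of our method works for many more groups, and gives a negative answer to the question of Seth and Vilalta.

\begin{mainthm}[\ref{thm:Nuclear},~\ref{cor:Villadsen}]\label{main:B}
Let $G$ be a countable group that is not inner amenable, and let $B$ be a separable \ca{}. Then $B\otimes C_r^*(G)$ is $\Z$-stable if and only if $B$ is. In particular, $B\otimes C_r^*(\F_2)$ is not $\Z$-stable if $B$ is a Villadsen algebra without strict comparison.
\end{mainthm}

Together with \cite{SV}, Theorem~\ref{main:A} shows that pureness cannot take the place of $\Z$-stability in a classification of exact \ca{s}.

\begin{maincor}[\ref{cor:Family}]\label{main:C}
There are uncountably many unital, simple, separable, exact, pure \ca{s}, no two stably isomorphic, which have the same Elliott invariant and the same Cuntz semigroup, and which all become isomorphic after tensoring with $\Z$.
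\end{maincor}

The same method determines all tensor factors of a product of hyperbolic group \ca{s}.

\begin{mainthm}[\ref{thm:UPF}]\label{main:D}
Let $G_1,\dots,G_n$ be ICC hyperbolic groups, and suppose that
\[
C_r^*(G_1)\otimes\dots\otimes C_r^*(G_n)\cong B_1\otimes\dots\otimes B_m
\]
for some \ca{s} $B_1,\dots,B_m$. Then $\{1,\dots,n\}$ is a disjoint union of (possibly empty) sets $S_1,\dots,S_m$ such that each $B_j$ is stably isomorphic to $\bigotimes_{i\in S_j}C_r^*(G_i)$.
\end{mainthm}

The closest earlier results concern von Neumann algebras. They are the unique prime factorization theorem of Ozawa and Popa \cite{OP}, Popa's uniqueness of the McDuff decomposition \cite{Pop}, and the work of Isono \cite{Iso} and Isono--Marrakchi \cite{IM} on tensor factors. These are the models for our statements, but they do not recover \ca{s}. Indeed, at every extremal trace the algebras of Corollary~\ref{main:C} generate the same II$_1$ factor. Likewise, Theorem~\ref{main:D} determines each factor $C_r^*(\F_k)$, and hence $k$, although all free group factors are isomorphic by the recent preprints \cite{OAI,Shl}.

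\subsection*{Strategy of the proof}
Put $A=C_r^*(G)$. The \ca{} $\cS(A)$ generated by the left and right regular representations contains the compact operators $\K$, as Akemann and Ostrand discovered for $\F_2$ \cite{AO}. Hence $B\otimes\K$ is an ideal of $B\otimes\cS(A)$. Our aim is to describe this ideal in terms of $D=B\otimes A$ alone. Theorem~\ref{main:B} needs less than this and is proved first, in Section~\ref{sec:Nuclear}.

As a substitute for traces, we use the semifinite factor representations $\pi\otimes\lambda$ of $D$, where $\pi$ is an irreducible representation of $B$. The standard form of $\pi\otimes\lambda$ determines $\pi(B)\otimes\K$ (Lemma~\ref{lem:Recover}). The difficulty is that a second decomposition $D=B'\otimes A'$ may single out different representations. Section~\ref{sec:Factor} controls this through a dichotomy for arbitrary factor representations of $D$. In Section~\ref{sec:Cancel} we deduce that $D$ is a direct sum of two ideals. On the first, the two decompositions single out the same representations. On the second, $A$ is a stable tensor factor of $B'$ and $A'$ is one of $B$, with a common cofactor. Theorem~\ref{main:A} follows, and Section~\ref{sec:Appl} contains the remaining results.

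\section{Preliminaries}

We write $\odot$, $\otimes$ and $\vt$ for the algebraic, minimal and von Neumann tensor products. We write $[X]$ for the closed linear span of $X$, and $\Mult(B)$ for the multiplier algebra of $B$. The notation $B\sim C$ means $B\otimes\K\cong C\otimes\K$. Representations are nondegenerate.

\begin{lem}\label{lem:Basic}
Let $B$ and $C$ be \ca{s}.
\begin{enumerate}
\item If $C$ is simple and exact, then every ideal of $B\otimes C$ has the form $I\otimes C$ for an ideal $I$ of $B$, and the quotient is $(B/I)\otimes C$.
\item If $B$ and $C$ are separable and exact, then $(P,Q)\mapsto\ker(B\otimes C\to B/P\otimes C/Q)$ is an order isomorphism from $\Prim(B)\times\Prim(C)$ onto $\Prim(B\otimes C)$.
\item A short exact sequence with a completely positive splitting stays exact after tensoring with $B$. If its ideal and quotient are exact \ca{s}, so is its middle term.
\item If $C$ is exact, then the canonical map $B^{**}\odot C^{**}\to(B\otimes C)^{**}$ is continuous for the minimal norm.
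\end{enumerate}
\end{lem}
\begin{proof}
See \cite[Corollary~9.4.6]{BO} for (1), \cite[Section~IV.3.4]{Bla} for (2), and \cite[Section~3.7]{BO} for (3). Part (4) is Kirchberg's theorem that exactness implies property~C \cite[Theorem~9.3.1]{BO}.
\end{proof}

\begin{pgr}[Standard forms]
Let $L^2(N)$ be the standard form of a von Neumann algebra $N$, with conjugation $J$ and right action $\eta x=Jx^*J\eta$ \cite{Haa}. Every normal state $\psi$ is implemented by a unique unit vector $\xi_\psi$ in the positive cone.

For a \ca{} $D$, put $D^e=D\otimes_{\max}D^{\op}$. A representation $\sigma$ of $D$ gives a representation $\sigma^e$ of $D^e$ on $L^2(\sigma(D)'')$, defined by
\[
\sigma^e(a\otimes b^{\op})\eta=\sigma(a)\,\eta\,\sigma(b).
\]
It depends only on the quasi-equivalence class of $\sigma$, and it is irreducible if $\sigma$ is a factor representation.
\end{pgr}

\begin{defn}\label{dfn:Gap}
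Let $A$ be a separable unital \ca{} with a faithful tracial state $\tau$. Let $(\lambda,H,\Omega)$ be its GNS triple, identify $A$ with $\lambda(A)$, and put
\[
M=A'',\qquad R=JAJ,\qquad \cS(A)=[AR]=\lambda^e(A^e).
\]
We say that $A$ has \emph{spectral gap} if $\K(H)\subseteq\cS(A)$.
\end{defn}

Since $\Omega$ is cyclic, spectral gap holds as soon as $\cS(A)$ contains the projection $P_\Omega$ onto $\mathbb C\Omega$. It implies that $M$ is a factor without property~$\Gamma$; see \cite[Theorem~2.1]{Con}.

Group \ca{s} always carry their canonical trace. If $G$ is not inner amenable, then $C_r^*(G)$ has spectral gap \cite{Pas}. Indeed, $P_\Omega$ is then the spectral projection, at the isolated point $1$, of a self-adjoint average of finitely many unitaries $\lambda_gJ\lambda_gJ$.

\begin{ntn}
Let $\cG$ be the class of nontrivial countable groups that are $\mathrm C^*$-simple, weakly amenable and bi-exact. It contains every ICC hyperbolic group. The three properties are proved in \cite[Theorem~2.35]{DGO}, \cite{Oza08} and \cite[Sections~5.3 and~15.2]{BO}, respectively.
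\end{ntn}

We will use membership in $\cG$ only through the following lemma.

\begin{lem}\label{lem:Group}
Let $G\in\cG$ and $A=C_r^*(G)$.
\begin{enumerate}
\item $A$ is simple and exact, and has a unique tracial state.
\item There is a short exact sequence
\[
0\to\K(H)\to\cS(A)\to A\otimes A^{\op}\to0
\]
with a completely positive splitting, in which $aJb^*J$ is sent to $a\otimes b^{\op}$. In particular, $A$ has spectral gap, and $\lambda^e$ does not factor through $A\otimes A^{\op}$.
\item $M$ is a \textup{II}$_1$ factor which is not a tensor product of two \textup{II}$_1$ factors.
\item There are normal finite-rank maps $m_n\colon M\to A$ such that $\sup_n\|m_n\|_{\mathrm{cb}}<\infty$ and $\|m_n(a)-a\|\to0$ for all $a\in A$.
\end{enumerate}
\end{lem}
\begin{proof}
Bi-exact groups are exact by definition. Nontrivial $\mathrm C^*$-simple groups are nonamenable, are ICC, and have the unique trace property \cite{BKKO}. This gives (1).

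By \cite[Lemma~15.1.4]{BO}, there is a unital completely positive map $\theta\colon A\otimes A^{\op}\to\Bd(H)$ with $\theta(a\otimes b^{\op})-aJb^*J\in\K(H)$. If $\cS(A)\cap\K(H)$ were zero, then $\lambda^e$ would factor through $A\otimes A^{\op}$, and $G$ would be amenable. As $\cS(A)$ is irreducible, it therefore contains $\K(H)$. Since $A\otimes A^{\op}$ is simple, (2) follows.

Part (3) is a consequence of Ozawa's solidity theorem \cite{Oza04}. Part (4) is weak amenability: the maps $m_n$ are the multipliers given by finitely supported functions.
\end{proof}

\begin{ntn}\label{ntn:Sigma}
Let $A$ have spectral gap, let $D=B\otimes A$, and let $\pi$ be an irreducible representation of $B$ on $H_\pi$. We write $\sigma_\pi=\pi\otimes\lambda$. This representation of $D$ generates the semifinite factor $\Bd(H_\pi)\vt M$, whose standard form is $H_\pi\otimes\overline{H_\pi}\otimes H$. Thus $\sigma_\pi^e$ factors through the quotient $B\otimes B^{\op}\otimes\cS(A)$ of $D^e$, on which it is given by $\pi\otimes\pi^{\op}\otimes\id$.
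\end{ntn}

\section{\texorpdfstring{Nuclear tensor factors of $B\otimes C_r^*(G)$}{Nuclear tensor factors}}\label{sec:Nuclear}

This section shows that tensoring with an algebra with spectral gap cannot create a simple nuclear tensor factor. A more elaborate version of the argument reappears in Proposition~\ref{prp:Unmatched}.

\begin{theorem}\label{thm:Nuclear}
Let $A$ have spectral gap, and let $B$ be a separable \ca{}. Suppose that $B\otimes A\cong B'\otimes C$, where $C$ is simple and nuclear. Then $B\sim E\otimes C$ for some \ca{} $E$.

In particular, $B\otimes A$ is $\Z$-stable if and only if $B$ is.
\end{theorem}
\begin{proof}
Regard $B'$ and $C$ as commuting subalgebras of $\Mult(B\otimes A)\subseteq\Mult(B\otimes\cS(A))$. The algebra $R$ commutes with $B\otimes A$, and hence with $B'$ and $C$. Thus $Q=[B'R]$ is a \ca{} that commutes with $C$, and
\[
[QC]=[(B\otimes A)R]=B\otimes\cS(A).
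\]
Since $C$ is nuclear, $B\otimes\cS(A)$ is a quotient of $Q\otimes C$. Two applications of Lemma~\ref{lem:Basic}(1) show that its ideal $B\otimes\K(H)$ is isomorphic to $E\otimes C$, where $E$ is an ideal in a quotient of $Q$.

If $B\otimes A$ is $\Z$-stable, we can take $C=\Z$. Then $B\otimes\K$ is $\Z$-stable, and so is its hereditary subalgebra $B$ \cite[Corollary~3.1]{TW}. The converse is clear.
\end{proof}

\begin{cor}\label{cor:Villadsen}
Let $B$ be a unital separable ASH-algebra without strict comparison. Then $B\otimes C_r^*(\F_2)$ is pure but not $\Z$-stable.
\end{cor}
\begin{proof}
Pureness is \cite[Theorem~6.7]{SV}. The algebra $B$ is not $\Z$-stable \cite{Ror} and $\F_2$ is not inner amenable, so Theorem~\ref{thm:Nuclear} applies.
\end{proof}

\section{\texorpdfstring{Factor representations of $B\otimes C_r^*(G)$}{Factor representations}}\label{sec:Factor}

A factor representation of $B\otimes A$ need not be a tensor product of representations. We show here that, for $A=C_r^*(G)$ with $G\in\cG$, its standard form is nevertheless weakly contained in a tensor product of standard forms. This yields the dichotomy of Theorem~\ref{thm:Dichotomy}.

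The tool is Proposition~\ref{prp:Weak}, which combines two known ideas. One is the use of self-polar forms and a power trick to deal with completely bounded maps, due to Haagerup and Pisier \cite[Chapters~22 and~23]{Pis}. The other is the relation between expectations and weak containment of standard forms \cite{BMO}. We give a full proof of the version we need, starting from the variational formula of Pusz and Woronowicz \cite{PW}.

\begin{ntn}
For a normal state $\psi$ on a von Neumann algebra $N$, and for $x\in N$ and $t>0$, put
\[
s_\psi(x)=\langle\xi_\psi x,x\xi_\psi\rangle,\qquad
K_t(x,\psi)=\inf_{y\in N}\Big(\psi\big((x-y)^*(x-y)\big)+t^{-1}\psi(yy^*)\Big).
\]
Note that $K_t(x,\psi)\leq\|x\|^2\min(1,t^{-1})$.
\end{ntn}

\begin{lem}\label{lem:PW}
We have
\begin{equation}\label{eq:PW}
s_\psi(x)=\frac1\pi\int_0^\infty K_t(x,\psi)\,t^{-1/2}\,dt
\end{equation}
and
\begin{equation}\label{eq:Dyadic}
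\tfrac25\,s_\psi(x)\leq\sum_{k\in\mathbb Z}2^kK_{4^k}(x,\psi)\leq4\,s_\psi(x).
\end{equation}
In particular, $\psi\mapsto s_\psi(x)$ is concave.
\end{lem}
\begin{proof}
Let $p$ be the support of $\psi$. Neither $s_\psi(x)$ nor $K_t(x,\psi)$ changes if we replace $N$ by $pNp$ and $x$ by $pxp$. For $K_t$, one inequality follows by compressing $y$, and the other by taking $y\in pNp+(1-p)xp$. We may thus assume that $\psi$ is faithful.

Let $\Delta$ be the modular operator of $\xi=\xi_\psi$. Then $\xi y=\Delta^{1/2}y\xi$ for $y\in N$, and $N\xi$ is a core for $\Delta^{1/2}$. By the spectral theorem,
\[
s_\psi(x)=\langle\Delta^{1/2}x\xi,x\xi\rangle,\qquad
K_t(x,\psi)=\langle\Delta(t+\Delta)^{-1}x\xi,x\xi\rangle.
\]
Now \eqref{eq:PW} follows from $\mu^{1/2}=\frac1\pi\int_0^\infty\mu(t+\mu)^{-1}t^{-1/2}\,dt$. For \eqref{eq:Dyadic}, let $\mu>0$ and put $r_k=2^k\mu^{-1/2}$. Then $2^k\mu(4^k+\mu)^{-1}=\mu^{1/2}r_k/(1+r_k^2)$. The sum $\sum_kr_k/(1+r_k^2)$ is at most $\sum_k\min(r_k,r_k^{-1})\leq4$. It is at least $2/5$ because some $r_k$ lies in $[1,2)$.
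\end{proof}

\begin{prop}\label{prp:Weak}
Let $D$ be a separable unital $\mathrm C^*$-subalgebra of a von Neumann algebra $W$. Let $\sigma$ be a representation of $D$ on a separable Hilbert space, and put $N=\sigma(D)''$. Assume that $\sigma$ extends to a completely bounded map $\Theta\colon W\to N$. Then $\sigma^e$ is weakly contained in the representation of $D^e$ on $L^2(W)$.
\end{prop}
\begin{proof}
Fix a faithful normal state $\varphi$ on $N$. For a finite family $x=(x_i)$ in $D$, put
\[
\alpha(x)=\sum_is_\varphi(\sigma(x_i)),\qquad\beta(x)=\sup_\psi\sum_is_\psi(x_i).
\]
Here and below, $\psi$ ranges over the normal states of $W$.\medskip

\noindent\textbf{Claim 1.} $\alpha(x)\leq20\|\Theta\|_{\mathrm{cb}}^2\,\beta(x)$.\medskip

Fix $m\in\mathbb N$. For a family $y=(y_{ik})_{i,\,|k|\leq m}$ in $W$, set
\[
F(y)=\sum_{i,k}2^k(x_i-y_{ik})^*(x_i-y_{ik})+\sum_{i,k}2^{-k}y_{ik}y_{ik}^*.
\]
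The set $Z=\{z\in W_{\mathrm{sa}}:z\geq F(y)\text{ for some }y\}$ is convex. A bound on $\|z\|$ gives a bound on every $\|y_{ik}\|$, and $\psi\circ F$ is weak$^*$ lower semicontinuous for every $\psi$. Hence $Z$ is weak$^*$ closed, by the Krein--\v Smulian theorem.

We have $4\beta(x)1\in Z$. Otherwise, some nonzero normal self-adjoint functional has infimum on $Z$ strictly larger than its value at $4\beta(x)1$. This functional is positive since $Z+W_+\subseteq Z$, so we may take it to be a state $\psi$. But $\inf_y\psi(F(y))\leq4\beta(x)$ by \eqref{eq:Dyadic}, a contradiction.

Choose $y$ with $F(y)\leq4\beta(x)1$. Then the column with entries $2^{k/2}(x_i-y_{ik})$ and the row with entries $2^{-k/2}y_{ik}$ both have norm at most $2\beta(x)^{1/2}$. Applying $\Theta$ to them gives
\[
\sum_i\sum_{|k|\leq m}2^kK_{4^k}(\sigma(x_i),\varphi)\leq8\|\Theta\|_{\mathrm{cb}}^2\,\beta(x).
\]
The claim follows from \eqref{eq:Dyadic} by letting $m\to\infty$.\medskip

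\noindent\textbf{Claim 2.} If the $x_i$ are self-adjoint, then $\alpha(x)\leq\beta(x)$.\medskip

The operator $T=\sum_ix_iJx_iJ$ on $L^2(W)$ is self-adjoint, commutes with $J$, and preserves the positive cone. A $J$-fixed vector can be written as $\eta=\eta_+-\eta_-$ with $\eta_\pm$ orthogonal and in the cone, and then
\[
|\langle T\eta,\eta\rangle|\leq\langle T(\eta_++\eta_-),\eta_++\eta_-\rangle\leq\beta(x)\|\eta\|^2.
\]
Thus $\|T\|\leq\beta(x)$.

Let $T_N=\sum_i\sigma(x_i)J\sigma(x_i)J$ on $L^2(N)$, and let $w$ be the family of all words of length $2n$ in the $x_i$. Then $\alpha(w)=\langle T_N^{2n}\xi_\varphi,\xi_\varphi\rangle$ and $\beta(w)\leq\|T\|^{2n}$. Jensen's inequality and Claim~1 give
\[
\alpha(x)^{2n}=\langle T_N\xi_\varphi,\xi_\varphi\rangle^{2n}\leq\alpha(w)\leq20\|\Theta\|_{\mathrm{cb}}^2\,\beta(x)^{2n}.
\]
Taking $2n$-th roots and letting $n\to\infty$ proves the claim.\medskip

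Now let $a\in D_{\mathrm{sa}}$, and apply Claim~2 to the family formed by $1+\varepsilon a$ and the $\varepsilon^{1/2}x_i$. We have $s_\psi(1+\varepsilon a)=1+2\varepsilon\psi(a)+\varepsilon^2s_\psi(a)$. Subtracting $1$, dividing by $\varepsilon$ and letting $\varepsilon\to0$, we get
\begin{equation}\label{eq:Linear}
\sum_is_\varphi(\sigma(x_i))+2\varphi(\sigma(a))\leq\sup_\psi\Big(\sum_is_\psi(x_i)+2\psi(a)\Big).
\end{equation}

Given $x_1,\dots,x_r\in D_{\mathrm{sa}}$, consider the set of points $(t_i,\psi(x_i))_{i\leq r}\in\mathbb R^{2r}$ with $t_i\leq s_\psi(x_i)$ for all $i$. It is convex by Lemma~\ref{lem:PW}. A linear functional that is bounded above on it has nonnegative coefficients $c_i$ at the $t_i$. So \eqref{eq:Linear}, applied to the $c_i^{1/2}x_i$ and to real linear combinations $a$ of the $x_i$, shows that no functional separates the point $(s_\varphi(\sigma(x_i)),\varphi(\sigma(x_i)))_{i\leq r}$ from the closure of this set. As $D$ is separable, there is therefore a sequence $(\psi_n)$ such that
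\[
\psi_n(x)\to\varphi(\sigma(x))\quad\text{and}\quad\liminf_ns_{\psi_n}(x)\geq s_\varphi(\sigma(x))\qquad(x\in D_{\mathrm{sa}}).
\]

By Kaplansky's density theorem, the infimum defining $K_t(\sigma(x),\varphi)$ can be taken over $\sigma(D)$. Hence $\limsup_nK_t(x,\psi_n)\leq K_t(\sigma(x),\varphi)$. By \eqref{eq:PW} and the dominated form of Fatou's lemma, it follows that $s_{\psi_n}(x)\to s_\varphi(\sigma(x))$.

The form $(x,y)\mapsto\langle x\xi_\psi y,\xi_\psi\rangle$ is real and symmetric on self-adjoint elements. By polarization, the vector states of the $\xi_{\psi_n}$ converge on $D^e$ to that of $\xi_\varphi$. Since $\xi_\varphi$ is cyclic for $\sigma^e$, this finishes the proof.
\end{proof}

\begin{theorem}\label{thm:Dichotomy}
Let $G\in\cG$ and $A=C_r^*(G)$. Let $B$ be a separable \ca{}, and let $\sigma$ be a factor representation of $B\otimes A$ on a separable Hilbert space. Then exactly one of the following holds:
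\begin{itemize}
\item[(i)] $\sigma$ is quasi-equivalent to $\varrho\otimes\lambda$ for a factor representation $\varrho$ of $B$;
\item[(ii)] $\sigma^e$ factors through $(B\otimes_{\max}B^{\op})\otimes A\otimes A^{\op}$.
\end{itemize}
\end{theorem}
\begin{proof}
We first show that $\sigma^e$ factors through $B^e\otimes\cS(A)$. For this we may replace $B$ by its unitization. Put $N=\sigma(B\otimes A)''$ and $W=B^{**}\vt M$. By Lemma~\ref{lem:Basic}(4), $\sigma$ extends to a $^*$-homomorphism $\tilde\sigma\colon B^{**}\otimes A\to N$. With $m_n$ as in Lemma~\ref{lem:Group}(4), the maps $\id\otimes m_n$ send $W$ into $B^{**}\otimes A$ and are uniformly completely bounded. Any point-weak$^*$ cluster point of the maps $\tilde\sigma\circ(\id\otimes m_n)$ is a completely bounded extension of $\sigma$ to $W$. By Proposition~\ref{prp:Weak}, $\sigma^e$ is weakly contained in $L^2(W)=L^2(B^{**})\otimes H$. It therefore factors through $B^e\otimes\cS(A)$.

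Recall that $\sigma^e$ is irreducible. If it does not vanish on the ideal $B^e\otimes\K(H)$, then it is the tensor product of a representation of $B^e$ with the identity representation of $\cS(A)$. Restricting to the left action of $B\otimes A$ gives (i). If it does vanish on this ideal, then (ii) holds by Lemmas~\ref{lem:Group}(2) and~\ref{lem:Basic}(3).

The two cases exclude each other. In case (i) the representation of $A^e$ on $L^2(N)$ is a multiple of $\lambda^e$, while in case (ii) it factors through $A\otimes A^{\op}$.
\end{proof}

\section{Cancellation}\label{sec:Cancel}

We now compare two tensor decompositions of one algebra and prove Theorem~\ref{main:A}. Throughout this section,
\[
D=B_1\otimes A_1=B_2\otimes A_2,
\]
where $B_i$ is separable and $A_i$ has spectral gap. Thus $B_i\subseteq D$ and $A_i\subseteq\Mult(D)$. We write $\lambda_i,H_i,M_i,R_i$ for the objects that Definition~\ref{dfn:Gap} attaches to $A_i$, and we abbreviate $\cS_i=\cS(A_i)$ and $\K_i=\K(H_i)$.

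\begin{defn}
Irreducible representations $\pi_1$ of $B_1$ and $\pi_2$ of $B_2$ form a \emph{matched pair} if the representations $\sigma_{\pi_1}$ and $\sigma_{\pi_2}$ of $D$ are quasi-equivalent. An irreducible representation is \emph{matched} if it belongs to such a pair.
\end{defn}

\begin{lem}\label{lem:Recover}
Let $(\pi_1,\pi_2)$ be a matched pair. Assume that
\begin{enumerate}
\item $B_1$ and $B_2$ are simple; or
\item $A_i=C_r^*(G_i)$ with $G_i\in\cG$, for $i=1,2$.
\end{enumerate}

Then $\pi_1(B_1)\sim\pi_2(B_2)$.
\end{lem}
\begin{proof}
Use the quasi-equivalence to regard $\sigma_{\pi_1}$ and $\sigma_{\pi_2}$ as one map $\sigma\colon D\to N$ into a semifinite factor. For each $i$ we have $L^2(N)=H_{\pi_i}\otimes\overline{H_{\pi_i}}\otimes H_i$, and
\[
\cJ_i=\pi_i(B_i)\otimes\pi_i^{\op}(B_i^{\op})\otimes\K_i
\]
is a nonzero ideal of $\sigma^e(D^e)=\pi_i(B_i)\otimes\pi_i^{\op}(B_i^{\op})\otimes\cS_i$.

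These two ideals coincide. In case (1), both are simple ideals of an irreducible \ca{}. In case (2), both are the kernel of the map $\sigma^e(D^e)\to\sigma(D)\otimes\sigma(D)^{\op}$ that sends $\sigma^e(a\otimes b^{\op})$ to $\sigma(a)\otimes\sigma(b)^{\op}$, by Lemmas~\ref{lem:Group}(2) and~\ref{lem:Basic}(3). Write $\cJ=\cJ_1=\cJ_2$.

Let $\mathfrak n\subseteq N'$ be the set of elements that are square-integrable for a faithful normal semifinite trace on the factor $N'$. It does not depend on the choice of trace. We claim that
\begin{equation}\label{eq:Recover}
[\mathfrak n\cJ]=\pi_i(B_i)\otimes\K\big(\overline{H_{\pi_i}}\otimes H_i\big)\qquad(i=1,2).
\end{equation}
Since the left-hand side does not depend on $i$, this will prove the lemma.

We have $N'=1\otimes\Bd(\overline{H_{\pi_i}})\vt M_i'$, so we can view $x\in\mathfrak n$ as an operator on $\overline{H_{\pi_i}}\otimes H_i$. The squared Hilbert--Schmidt norm of $x(1\otimes P_\Omega)$ is the value at $x^*x$ of the product trace, and is thus finite. As $x$ commutes with $1\otimes A_i$ and $\K_i=[A_iP_\Omega A_i]$, the operator $x(1\otimes k)$ is compact for every $k\in\K_i$. This gives the inclusion $\subseteq$ in \eqref{eq:Recover}. The reverse inclusion holds because $\mathfrak n$ contains $f\otimes1$ for every finite-rank operator $f$ on $\overline{H_{\pi_i}}$.
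\end{proof}

For the rest of the section we assume that $A_i=C_r^*(G_i)$ with $G_i\in\cG$. By Lemma~\ref{lem:Basic}(1), the ideal lattices of $B_1$, $D$ and $B_2$ are then canonically identified, and $\ker\sigma_\pi=\ker\pi\otimes A_i$ for every irreducible representation $\pi$ of $B_i$.

\begin{lem}\label{lem:Clopen}
Let $\{i,j\}=\{1,2\}$. An irreducible representation $\pi$ of $B_i$ is
\begin{enumerate}
\item unmatched if and only if $\sigma_\pi^e$ factors through $B_j^e\otimes A_j\otimes A_j^{\op}$;
\item matched if and only if $\sigma_\pi^e$ factors through $B_j\otimes B_j^{\op}\otimes\cS_j$.
\end{enumerate}

Consequently, $B_i=B_i'\oplus B_i''$, where the irreducible representations of $B_i'$ are the matched ones. Moreover, $B_1'\otimes A_1=B_2'\otimes A_2$ and $B_1''\otimes A_1=B_2''\otimes A_2$.
\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:Dichotomy} to $\sigma_\pi$ and the decomposition $D=B_j\otimes A_j$. If $\pi$ is matched, then case (i) holds. Conversely, assume case (i) and put $P=\varrho(B_j)''$. Then $P\vt M_j\cong\Bd(H_\pi)\vt M_i$, so $P$ is semifinite. If $P$ had type II, then an amplification of $M_i$, and hence $M_i$ itself, would be a tensor product of two II$_1$ factors. By Lemma~\ref{lem:Group}(3), $P$ has type I. So $\varrho$ is quasi-equivalent to an irreducible representation, and $\pi$ is matched. This proves (1).

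The forward implication in (2) is contained in Notation~\ref{ntn:Sigma}. For the converse, suppose that $\sigma_\pi^e$ factors through $B_j\otimes B_j^{\op}\otimes\cS_j$ and that $\pi$ is unmatched. By (1), $\sigma_\pi^e$ vanishes on $B_j\otimes B_j^{\op}\otimes\K_j$. It thus factors through $D\otimes D^{\op}$, and extends to $\Mult(D)\otimes\Mult(D)^{\op}\supseteq A_i\otimes A_i^{\op}$. But $A_i^e$ acts by a multiple of $\lambda_i^e$, which contradicts Lemma~\ref{lem:Group}(2).

Next, for any ideal $I$ of $D^e$, the set $Y=\{\pi:\sigma_\pi^e(I)=0\}$ is closed in the spectrum of $B_i$. Indeed, let $\pi$ lie in the closure of $Y$. A vector state $\varphi$ of $\pi$ is then a weak$^*$ limit of vector states $\varphi_\nu$ of members of $Y$ \cite[Theorem~3.4.10]{Dix}. Let $\omega$ be the vector state of $\Omega$ on $\cS_i$. The states $\varphi_\nu\otimes\varphi_\nu^{\op}\otimes\omega$ vanish on $I$, and so does their limit $\varphi\otimes\varphi^{\op}\otimes\omega$. The GNS representation of this limit is $\sigma_\pi^e$, so $\pi\in Y$.

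By (1) and (2), the matched representations therefore form a clopen set. This gives $B_i=B_i'\oplus B_i''$. The ideal $B_i''\otimes A_i$ is the intersection of the kernels of the $\sigma_\pi$ with $\pi$ matched, so it does not depend on $i$. The same then holds for its annihilator $B_i'\otimes A_i$.
\end{proof}

We treat the two summands in turn.

\begin{prop}\label{prp:Matched}
Assume that all irreducible representations of $B_1$ and $B_2$ are matched. If $B_1$ is prime or $G_1$ has property \textup{(T)}, then $B_1\sim B_2$.
\end{prop}
\begin{proof}
If $B_1$ is prime, then it has a faithful irreducible representation $\pi_1$, since it is separable. A representation $\pi_2$ matched with $\pi_1$ is faithful as well, and Lemma~\ref{lem:Recover} applies.

Now assume that $G_1$ has property (T). Let $(\pi_1,\pi_2)$ be a matched pair. On $H_{\pi_2}\otimes H_2$, the algebra $D$ generates a copy of $\Bd(H_{\pi_1})\vt M_1$ whose commutant is the right action of $M_2$. Hence there is a unitary equivalence of $D$--$M_2$-bimodules
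\begin{equation}\label{eq:Bimodule}
H_{\pi_2}\otimes H_2\cong H_{\pi_1}\otimes X,
\end{equation}
where $X$ is an $M_1$--$M_2$-bimodule on which the two factors are each other's commutants. Such a bimodule is irreducible, and it is invertible for Connes fusion $\boxtimes$, with inverse $\overline X$. As an $A_1$--$M_2$-bimodule, the left-hand side of \eqref{eq:Bimodule} is a multiple of $X$. So the isomorphism class $X(\pi_2)$ of $X$ depends only on $\pi_2$.\medskip

\noindent\textbf{Claim.} The map $\pi_2\mapsto X(\pi_2)$ is locally constant on the spectrum of $B_2$.\medskip

Fix an invertible $M_1$--$M_2$-bimodule $Y$. The left action of $A_2$ on $\overline Y$ gives a unital $^*$-homomorphism $\Mult(D)\to\Mult(B_2\otimes\K(\overline Y))$ whose range commutes with the right action of $M_1$ on $\overline Y$. Since $A_1\subseteq\Mult(D)$, conjugation by the canonical unitaries of $A_1$ defines a unitary representation of $G_1$ in $\Mult(B_2\otimes\K(\overline Y))$. Let $p$ be the image of the Kazhdan projection of $C^*(G_1)$. The set of those $\pi_2$ with $(\pi_2\otimes\id)(p)\neq0$ is open.

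Fusing \eqref{eq:Bimodule} with $\overline Y$ gives
\[
H_{\pi_2}\otimes\overline Y\cong H_{\pi_1}\otimes\big(X(\pi_2)\boxtimes_{M_2}\overline Y\big),
\]
and $(\pi_2\otimes\id)(p)$ is the projection onto the $M_1$-central vectors. The irreducible bimodule $X(\pi_2)\boxtimes_{M_2}\overline Y$ has a nonzero central vector exactly when it is trivial, that is, when $X(\pi_2)\cong Y$. This proves the claim.\medskip

By the claim, $B_2$ is a $c_0$-direct sum of ideals on whose spectra $X(\pi_2)$ is constant. The algebras $D$ and $B_1$ decompose accordingly, and the two members of a matched pair belong to corresponding summands. We may thus assume that a single bimodule $X$ works in \eqref{eq:Bimodule} for all matched pairs.

Put $T_2=C^*(A_2,M_2^{\op})\subseteq\Bd(H_2)$ and $T_1=C^*(A_1,M_2^{\op})\subseteq\Bd(X)$. Clearly $\K_2\subseteq T_2$. The commutant of $M_1$ on $X$ is a finite factor. We can therefore write $X=q(\mathbb C^k\otimes H_1)$ for a projection $q\in M_k(M_1')$, with $M_2^{\op}=qM_k(M_1')q$. It follows that $T_1=qM_k(C^*(A_1,M_1'))q$, so $\K(X)\subseteq T_1$.

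Take the direct sum of \eqref{eq:Bimodule} over all matched pairs, up to equivalence. On this space we have
\[
T:=[D\,M_2^{\op}]=B_2\otimes T_2=B_1\otimes T_1,
\]
so both $I_2=B_2\otimes\K_2$ and $I_1=B_1\otimes\K(X)$ are ideals of $T$. An irreducible representation of $T$ that does not vanish on $I_i$ is the unique extension of $\pi_i\otimes\id$ for some irreducible representation $\pi_i$ of $B_i$. It is therefore one of the summands \eqref{eq:Bimodule}, and so it vanishes on neither $I_1$ nor $I_2$. Hence $I_1=I_2$, and $B_1\sim B_2$.
\end{proof}

\begin{prop}\label{prp:Unmatched}
Assume that no irreducible representation of $B_1$ or $B_2$ is matched. Then there is a separable \ca{} $E$ such that $B_1\sim E\otimes A_2$ and $B_2\sim E\otimes A_1$.
\end{prop}
\begin{proof}
Let $\{i,j\}=\{1,2\}$. Inside $B_i\otimes\cS_i=[DR_i]$, consider the \ca{} $C_i=[B_jR_i]$. It commutes with $A_j$, and $[C_iA_j]=B_i\otimes\cS_i$. We first show that multiplication gives an identification
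\begin{equation}\label{eq:Split}
C_i\otimes A_j=B_i\otimes\cS_i.
\end{equation}

Let $\pi$ be an irreducible representation of $B_i$, and put $Q=B_j^e\otimes A_j^{\op}$. By Lemma~\ref{lem:Clopen}(1), $\sigma_\pi^e$ is a representation of $Q\otimes A_j$. It extends to $\Mult(Q)\otimes A_j$. Let $Q_\pi$ be the image of $\Mult(Q)$. Since $A_j$ is exact, the extension factors through $Q_\pi\otimes A_j$.

Both $B_j$ and $D^{\op}=B_j^{\op}\otimes A_j^{\op}$ act nondegenerately on $Q$. Hence $Q_\pi$ contains the left action of $B_j$ and the right action of $\Mult(D)\supseteq A_i$. It thus contains the image of $C_i$ under the representation $\pi\otimes1\otimes\id$ of $B_i\otimes\cS_i$ on $H_\pi\otimes\overline{H_\pi}\otimes H_i$. These representations are jointly faithful, so multiplication is continuous for the minimal norm on $C_i\odot A_j$. The resulting map on $C_i\otimes A_j$ is injective on $C_i\otimes1$, and hence injective by Lemma~\ref{lem:Basic}(1). This proves \eqref{eq:Split}.

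By Lemma~\ref{lem:Basic}(1) again, there are ideals $E_i\subseteq C_i$ with
\begin{equation}\label{eq:Cofactor}
B_1\otimes\K_1=E_1\otimes A_2\quad\text{and}\quad B_2\otimes\K_2=E_2\otimes A_1.
\end{equation}
The ideal $E_i$ is essential, because $B_i\otimes\K_i$ is essential in $B_i\otimes\cS_i$. It remains to prove that $E_1\sim E_2$.

Represent $E_2$ faithfully on a Hilbert space $L_2$, and extend this to a faithful representation of $C_2$. Then $C_2\otimes A_1=B_2\otimes\cS_2$ acts faithfully on $V=L_2\otimes H_1$, and its ideal $E_2\otimes A_1=B_2\otimes\K_2$ acts nondegenerately. We can therefore also write $V=L_1\otimes H_2$, with $B_2$ acting on $L_1$ and $\cS_2$ acting on $H_2$.

Let $R_1$ act on the second factor of $V=L_2\otimes H_1$. Since $B_1\subseteq C_2$ acts faithfully and nondegenerately on $L_2$, this gives a faithful representation of $B_1\otimes\cS_1$ on $V$ that extends the action of $D$. Both $B_2$ and $R_1$ commute with $\cS_2$, so $C_1=[B_2R_1]$ acts on $L_1$. The \ca{} $T=[DR_1R_2]\subseteq\Bd(V)$ thus has the two descriptions
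\[
T=C_2\otimes\cS_1=C_1\otimes\cS_2.
\]
Computing the ideals of $T$ generated by the two algebras in \eqref{eq:Cofactor}, in both descriptions, we obtain
\[
C_2\otimes\K_1=E_1\otimes\cS_2\quad\text{and}\quad E_2\otimes\cS_1=C_1\otimes\K_2.
\]
The product of these two ideals is $E_2\otimes\K_1$ according to the left-hand sides, and $E_1\otimes\K_2$ according to the right-hand sides. Hence $E_1\sim E_2$.
\end{proof}

\begin{theorem}\label{thm:Exchange}
Let $G_1,G_2\in\cG$, and let $B_1,B_2$ be separable \ca{s} with
\[
B_1\otimes C_r^*(G_1)\sim B_2\otimes C_r^*(G_2).
\]
Suppose that $B_1$ is prime or that $G_1$ has property \textup{(T)}. Then there are decompositions $B_i=B_i'\oplus B_i''$ and a separable \ca{} $E$ such that
\[
B_1'\sim B_2',\qquad B_1''\sim E\otimes C_r^*(G_2),\qquad B_2''\sim E\otimes C_r^*(G_1).
\]
If $B_1'\neq0$, then the factor $L(G_1)$ is isomorphic to an amplification of $L(G_2)$.

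In particular, if $G_1=G_2$, then $B_1\sim B_2$.
\end{theorem}
\begin{proof}
After replacing $B_i$ by $B_i\otimes\K$, we may identify the two tensor products. Lemma~\ref{lem:Clopen} gives the decompositions. Apply Proposition~\ref{prp:Matched} to the $B_i'$, noting that $B_1'$ is zero or prime if $B_1$ is prime. Apply Proposition~\ref{prp:Unmatched} to the $B_i''$. Finally, a matched pair gives an isomorphism $\Bd(H_{\pi_1})\vt L(G_1)\cong\Bd(H_{\pi_2})\vt L(G_2)$.
\end{proof}

\begin{rem}\label{rem:Stable}
Even an isomorphism of the tensor products need not give an isomorphism of $B_1$ and $B_2$. Let $B_1=C(S^5,M_2(\mathbb C))$. Let $B_2$ be the section algebra of the $M_2(\mathbb C)$-bundle over $S^5$ whose clutching function is the nonzero element of $\pi_4(U(2))\cong\pi_4(PU(2))\cong\mathbb Z/2$. Then $B_1\not\cong B_2$.

If $G$ is ICC and hyperbolic, then $\Z$ embeds unitally in $C_r^*(G)$ \cite{AGKP}. Since $\pi_4(U_2(\Z))\cong K_1(\Z)=0$ \cite{Jia}, the clutching function is null-homotopic in $U_2(C_r^*(G))$. Thus $B_1\otimes C_r^*(G)\cong B_2\otimes C_r^*(G)$.
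\end{rem}

\section{Unique factorization and classification}\label{sec:Appl}

In this final section we prove Theorem~\ref{main:D} and Corollary~\ref{main:C}. For the former we need a second way of finding matched pairs, which uses spectral gap in place of Theorem~\ref{thm:Dichotomy}.

\begin{prop}\label{prp:SameQuot}
Let $D=B_1\otimes A_1=B_2\otimes A_2$, where the $B_i$ are separable, simple and exact, and the $A_i$ have spectral gap. Assume that $B_1\otimes B_1^{\op}\otimes\cS(A_1)$ and $B_2\otimes B_2^{\op}\otimes\cS(A_2)$ are the same quotient of $D^e$. Then $B_1\sim B_2$.
\end{prop}
\begin{proof}
We keep the notation of Section~\ref{sec:Cancel}. Let $\pi_2$ be an irreducible representation of $B_2$, and put $N=\sigma_{\pi_2}(D)''$. Then $\sigma_{\pi_2}^e$ is a faithful irreducible representation of the common quotient, so it does not vanish on $B_1\otimes B_1^{\op}\otimes\K_1$. Hence $L^2(N)=L\otimes H_1$, where $B_1\otimes B_1^{\op}$ acts on $L$.

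Let $P$ and $Q$ be the von Neumann algebras generated on $L$ by $B_1$ and $B_1^{\op}$. Then $N=P\vt M_1$ and $N'=Q\vt M_1'$, so $Q=P'$. By Lemma~\ref{lem:Basic}(4), multiplication is continuous for the minimal norm on $P\odot P'$. Thus $P$ is injective \cite[Section~3.8]{BO}.

Since $P\vt M_1\cong\Bd(H_{\pi_2})\vt M_2$, the algebra $P$ is a semifinite factor. If it had type II, then by \cite{Con} the hyperfinite II$_1$ factor would be a tensor factor of $M_2$. This is impossible, as $M_2$ does not have property~$\Gamma$. So $P$ has type I, which means that $\pi_2$ is matched. Lemma~\ref{lem:Recover} now gives $B_1\sim B_2$.
\end{proof}

\begin{theorem}\label{thm:UPF}
Let $G_1,\dots,G_n\in\cG$, and write $A_S=\bigotimes_{i\in S}C_r^*(G_i)$ for $S\subseteq\{1,\dots,n\}$. Suppose that $A_{\{1,\dots,n\}}\cong B_1\otimes\dots\otimes B_m$. Then $\{1,\dots,n\}$ is a disjoint union of sets $S_1,\dots,S_m$ such that $B_j\sim A_{S_j}$ for each $j$.
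\end{theorem}
\begin{proof}
Identify the two algebras and call them $D$. Each $B_j$ is unital, simple, separable and exact, because $D$ is. The trace of $D$ is unique, so it is the product of its restrictions to the $B_j$. With respect to these traces,
\[
\cS(D)=\bigotimes_{i=1}^n\cS(C_r^*(G_i))=\bigotimes_{j=1}^m\cS(B_j).
\]
By Lemmas~\ref{lem:Group}(2) and~\ref{lem:Basic}(3), each $\cS(C_r^*(G_i))$ is exact and has exactly two primitive ideals, namely $0$ and the compact operators. Hence $\cS(D)$ and its subalgebras $\cS(B_j)$ are exact. Applying slice maps to $P_\Omega\in\cS(D)$ shows that each $B_j$ has spectral gap.

Lemma~\ref{lem:Basic}(2) gives an order isomorphism between $\prod_j\Prim(\cS(B_j))$ and the power set of $\{1,\dots,n\}$. Under it, a set $S$ corresponds to the quotient $A_S\otimes A_S^{\op}\otimes\cS(A_{S^c})$ of $\cS(D)$.

Each $\Prim(\cS(B_j))$ has least element $0$. It also has a greatest element, since the product does. As $B_j''$ is a factor, $B_j\odot B_j^{\op}$ embeds in $\cS(B_j)$. Hence $\cS(B_j)$ maps onto the simple algebra $B_j\otimes B_j^{\op}$, and the kernel of this map is the greatest element.

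Let $S_j$ be the set corresponding to the point that is greatest in coordinate $j$ and least in all other coordinates. Any two of these points have the least point as their infimum, and the supremum of all of them is the greatest point. So the $S_j$ are disjoint and cover $\{1,\dots,n\}$. With $C_j=\bigotimes_{k\neq j}B_k$, the definition of $S_j$ says that
\[
B_j\otimes B_j^{\op}\otimes\cS(C_j)\quad\text{and}\quad A_{S_j}\otimes A_{S_j}^{\op}\otimes\cS(A_{S_j^c})
\]
are the same quotient of $D^e$. Proposition~\ref{prp:SameQuot} gives $B_j\sim A_{S_j}$.
\end{proof}

For simple nuclear algebras with a trace, Proposition~\ref{prp:SameQuot} also extends cancellation well beyond the class $\cG$. The next result applies, for instance, to all countable ICC acylindrically hyperbolic groups \cite[Theorem~2.35]{DGO}.

\begin{cor}
Let $G_1,G_2$ be countable groups that have the unique trace property and are not inner amenable. Let $B_1,B_2$ be unital, simple, separable, nuclear \ca{s}, and assume that $B_1$ has a tracial state. If $B_1\otimes C_r^*(G_1)\cong B_2\otimes C_r^*(G_2)$, then $B_1\sim B_2$.
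\end{cor}
\begin{proof}
Write $A_i=C_r^*(G_i)$, and let $\tau$ be a tracial state on $D=B_1\otimes A_1=B_2\otimes A_2$. Since $A_i$ has a unique trace, $\tau$ is a product trace for both decompositions. By nuclearity and simplicity, the left and right actions of $B_i$ on $L^2(B_i,\tau)$ generate $B_i\otimes B_i^{\op}$. The image of $D^e$ on $L^2(D,\tau)$ is therefore $B_i\otimes B_i^{\op}\otimes\cS(A_i)$ for both $i$, and Proposition~\ref{prp:SameQuot} applies.
\end{proof}

We now return to the pure \ca{s} constructed in \cite{SV}.

\begin{cor}\label{cor:Family}
There is an uncountable family $(B_r)$ of unital simple separable AH-algebras such that the \ca{s} $P_r=B_r\otimes C_r^*(\F_2)$ have the following properties.
\begin{enumerate}
\item Each $P_r$ is simple, exact and pure, and has stable rank one.
\item The algebras $P_r\otimes\Z$ are all isomorphic. So are the Elliott invariants of the $P_r$, and so are their Cuntz semigroups.
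\item No two of the $P_r$ are stably isomorphic.
\end{enumerate}
\end{cor}
\begin{proof}
Toms constructed uncountably many unital simple separable AH-algebras $B_r$ that have the same Elliott invariant and are pairwise not Morita equivalent \cite[Section~5]{Tom}. Part (3) follows from Theorem~\ref{thm:Exchange}. Part (1) follows from \cite[Theorem~6.7]{SV} and \cite{Lin}.

By classification \cite{CGSTW}, the algebras $B_r\otimes\Z$ are all isomorphic, and hence so are the $P_r\otimes\Z$. Therefore the $P_r$ have the same $K$-groups, class of the unit, trace simplex and pairing. For algebras as in (1), these data determine the order on $K_0$ and the Cuntz semigroup \cite[Section~7.6]{APT}.
\end{proof}

Primeness and property (T) were used only in Proposition~\ref{prp:Matched}. Without them, the bimodule $X(\pi_2)$ can vary continuously with $\pi_2$, and our argument does not assemble the stable isomorphisms of Lemma~\ref{lem:Recover} into a global one. We therefore leave the following open.

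\begin{qst}
Does $B_1\otimes C_r^*(\F_2)\sim B_2\otimes C_r^*(\F_2)$ imply $B_1\sim B_2$ for all separable \ca{s} $B_1$ and $B_2$?
\end{qst}

\end{document}
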